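\documentclass[11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm,enumerate}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemme}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{hyp}{Hypothesis}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\K}{\mathbf{K}}
\newcommand{\jj}{\mathbf{j}}
\newcommand{\Lc}{\mathcal{L}}
\DeclareMathOperator{\Det}{Det}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\title{Sharp vacancy bounds for determinantal random balls\\ and Nazarov's uncertainty principle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let the centers of a random balls model form a determinantal process of $\R^d$ with a translation-invariant kernel. We prove that a set met by $N$ balls on average is vacant with probability at least $\exp(-N-C_dN^{1+1/d})$, whatever the set, the kernel and the radii. The Bessel process shows that the exponent is optimal. For planar kernels of Ginibre type the optimal exponent is $2$. These bounds are uncertainty principles. Our method also proves, in dimension two, the conjectured optimal form of Nazarov's inequality. In higher dimension it proves this form on average over the eigenvalues and, for bounded sets, up to a logarithmic factor in the exponent.
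\end{abstract}

\section*{Introduction}

Attach to each point $X_i$ of a stationary point process of $\R^d$ a ball with an independent random radius $R_i$. Such a model describes sessions on a communication channel ($d=1$), the zones served by the antennas of a wireless network ($d=2$), or a porous material ($d=3$). It is observed through the functionals
$$
M(\mu)=\sum_i\mu\big(B(X_i,R_i)\big),
$$
where $\mu$ is a measure, and through its vacancy probabilities, that is, the probabilities that no ball meets a given set. Percolation \cite{GKP} and complete covering \cite{Zhou} are other lines of research, which we do not pursue.

\medskip
For Poisson centers and heavy-tailed radii, zooming out produces Gaussian, Poissonian or stable fluctuations \cite{KLNS,BEK}. Breton, Clarenne and Gobard \cite{BCG} took determinantal centers, which repel each other, and found the same three limits. Their proof writes the Laplace transform of $M(\mu)$ as a Fredholm determinant and expands it:
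\begin{equation}\label{eq:expansion}
-\log\Det(I-T)=\Tr T+\sum_{n\ge2}\frac1n\Tr (T^n).
\end{equation}
The first term, $N=\Tr T$, is the Poissonian value. The whole effect of the repulsion lies in the remaining sum, which tends to $0$ in their regimes.

\medskip
We determine how large this effect can be. For every translation-invariant kernel, the remaining sum is at most $C_dN^{1+1/d}$ (Theorem~\ref{theo:main}). For every planar kernel of Ginibre type, it is at most $CN^2$ (Theorem~\ref{theo:ginibre}). Nothing is assumed about the geometry of the set or of the measure observed, nor about the decay of the kernel. The Bessel and Ginibre processes attain these exponents.

\medskip
The search for the most repulsive determinantal process goes back to \cite{LMR,BL}, where repulsion is measured by pair correlations. Vacancy probabilities are at most Poissonian \cite{BY}, and their asymptotics are known for special kernels and special sets: see \cite{Widom} for the sine process in an interval, \cite{HKPV} for the Ginibre process in a disc, and \cite{TSZ,GLS} for the Bessel process in a ball.

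\medskip
For general sets the question belongs to harmonic analysis. Let $S,\Sigma\subset\R^d$ have finite measure. Amrein and Berthier \cite{AB} and Benedicks \cite{Ben} showed that a non-zero function supported in $S$ cannot have its spectrum in $\Sigma$. The quantitative form of this statement is
\begin{equation}\label{eq:UP}
\int_{\R^d}|f|^2\le Ce^{C\omega}\Big(\int_{S^c}|f|^2+\int_{\Sigma^c}|\widehat f|^2\Big),\qquad f\in L^2(\R^d),
\end{equation}
where $C$ depends only on $d$. Nazarov \cite{Naz} proved it for $d=1$ with $\omega=|S||\Sigma|$. Jaming \cite{Jam07} proved it in every dimension with the same $\omega$, and with $\omega=(|S||\Sigma|)^{1/d}$ when one of the two sets is convex. The latter value cannot be improved, as a Gaussian function and two balls show, and it is conjectured to be admissible for all sets \cite{Jam07}. To our knowledge, $|S||\Sigma|$ was the best value known in terms of the measures alone. It gives the bound $C_dN^2$ for the remaining sum in \eqref{eq:expansion}.

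\medskip
We prove \eqref{eq:UP} with $\omega=(|S||\Sigma|)^{1/2}$ for all $d\ge2$ (Theorem~\ref{theo:nazarov}). \emph{This settles the conjecture in the plane.} For $d\ge3$ we do not prove the full conjecture. We prove it for bounded sets up to a power of the logarithm of the diameters, and we prove the averaged form that vacancy probabilities require.

\medskip
Kernels of Ginibre type need an analogue of \eqref{eq:UP} for the short-time Fourier transform and its finite-rank versions. Qualitative statements are due to \cite{Jam98,Jan,Wil,NR}, see also \cite{FG}, and Nicola and Tilli \cite{NT} found the exact bound for the Gaussian window. Proposition~\ref{prop:rank} gives the optimal exponential rate for all windows at once.

\medskip
Section~\ref{sec:model} sets up the model. Section~\ref{sec:bounds} states and proves the three theorems. Section~\ref{sec:examples} shows on examples that the exponents are optimal, and Section~\ref{sec:comments} contains some comments. Appendix~\ref{sec:appendix} collects the facts on conditioned determinantal processes used in the proofs.

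\section{Determinantal random balls model}\label{sec:model}

We write $|A|$ for Lebesgue measure, $\|f\|_A$ for the norm of $f$ in $L^2(A)$, and $\widehat f(\xi)=\int f(x)e^{-2\pi ix\cdot\xi}dx$. The projection onto the functions with spectrum in $\Sigma$ is $P_\Sigma$. All sets are Borel.

The centers form a determinantal process with a Hermitian kernel $K$, whose integral operator satisfies $0\le\K\le I$. Unlike in \cite{BCG}, the value $1$ may belong to the spectrum. We consider two classes of stationary processes.

\begin{hyp}\label{hyp:inv}
The kernel is translation invariant: $\widehat{\K f}=\varphi\widehat f$ for an integrable function $\varphi:\R^d\to[0,1]$. The intensity is $\lambda=\int\varphi$.
\end{hyp}

\begin{hyp}\label{hyp:gin}
The kernel is of Ginibre type: $d=2$ and
$$
K(z,w)=k(z-w)\,e^{-i\pi b\,z\wedge w},\qquad z\wedge w=z_1w_2-z_2w_1,
$$
where $b\neq0$ and $k\in L^2(\R^2)$ is continuous. The intensity is $\lambda=k(0)$.
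\end{hyp}

The radii are independent copies of a variable $R\ge 0$ with $\E[R^d]<\infty$, independent of the centers. This includes the heavy tails of \cite{BCG}. For a trace-class operator $0\le T\le I$ with eigenvalues $t_1\ge t_2\ge\cdots$, put
$$
\Lc(T)=-\log\Det(I-T)=-\sum_n\log(1-t_n).
$$
For an integrable function $p:\R^d\to[0,1]$, put
$$
T_p=\sqrt p\,\K\sqrt p,\qquad N=\Tr T_p=\lambda\int p .
$$

\begin{prop}\label{prop:laplace}
Let $A$ be compact and let $\mu$ be a finite positive measure. Then
\begin{align*}
\pp(\text{no ball meets }A)&=e^{-\Lc(T_p)}&&\text{for }p(x)=\pp\big(R\ge\dist(x,A)\big),\\
\E\big[e^{-M(\mu)}\big]&=e^{-\Lc(T_p)}&&\text{for }p(x)=1-\E\big[e^{-\mu(B(x,R))}\big].
\end{align*}
For Poisson centers of intensity $\lambda$, each left-hand side equals the corresponding $e^{-N}$.
\end{prop}

\begin{proof}
Both functions $p$ are integrable because $\E[R^d]<\infty$. Conditioning on the centers turns each left-hand side into $\E\prod_i(1-p(X_i))$. This equals $\Det(I-T_p)$ when $p$ has compact support \cite{ST,Sos}, and then in general by monotone convergence. The Poisson formula is classical.
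\end{proof}

In the first case, $N$ is the mean number of balls meeting $A$.

\section{Vacancy bounds and uncertainty principles}\label{sec:bounds}

\subsection*{Heuristics}

Suppose that $p=\ind_S$ and $\K=P_\Sigma$, so that $N=|S||\Sigma|$. If $S=\prod S_i$ and $\Sigma=\prod\Sigma_i$ are product sets, some coordinate has $|S_i||\Sigma_i|\le N^{1/d}$. Nazarov's theorem in that coordinate gives $1-t_n\ge ce^{-CN^{1/d}}$. At most $2N$ eigenvalues exceed $1/2$, so $\Lc(T_p)$ is at most of order $N^{1+1/d}$ for large $N$.

A general set has sections of all sizes. It must be treated piece by piece, starting from the smallest sections, and there may be arbitrarily many pieces. Two facts keep the total loss under control.
\begin{itemize}
\item In the determinant, the loss due to a piece is multiplied only by the mean number of points of that piece, given that the pieces not yet treated are empty. These means add up to $O(N)$.
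\item For the top eigenvalue, the logarithms of the losses add up. If $S$ and $\Sigma$ are reduced alternately, their sum is a sum of measures, of order $\sqrt N$.
\end{itemize}

\subsection*{General strategy}

Passing between rows and columns of a partial Fourier transform is reminiscent of the decoding of product codes and of Meshulam's proof of an uncertainty inequality for finite abelian groups \cite{Mes}. Cutting a set according to its successive sections is in the spirit of Knothe's map \cite{Kno}. The random lattice of Section~\ref{sec:gin} is borrowed from Nazarov \cite{Naz}.

Determinants are estimated through
\begin{equation}\label{eq:basic}
\Tr T\le\Lc(T)\le(1+\alpha)\Tr T\qquad\text{if }\|T\|\le1-e^{-\alpha}.
\end{equation}
This holds because $-\log(1-t)/t$ increases from $1$, and $\alpha/(1-e^{-\alpha})\le1+\alpha$. The next proposition disposes of small $N$ and reduces the problem to indicator functions and projections.

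\begin{prop}\label{prop:reduction}
If $N\le1/2$, then $\Lc(T_p)\le N+N^2$. For any $N$, let $P$ be an orthogonal projection such that $\K\le(I+P)/2$ and $\sqrt p\,P$ is Hilbert--Schmidt, and let $S=\{p>1/2\}$. Then
$$
\Lc(T_p)\le\Lc(\ind_SP\ind_S)+5N .
$$
\end{prop}

\begin{proof}
The first claim follows from $-\log(1-t)\le t+t^2$ on $[0,1/2]$. For the second, note that
$$
T_p\le\tfrac12\big(I+\sqrt pP\sqrt p\big),\qquad PpP\le\tfrac12\big(I+P\ind_SP\big).
$$
The operators $B^*B$ and $BB^*$ have the same non-zero eigenvalues. Hence the min-max principle gives $1-t_n(T_p)\ge\frac14\big(1-t_n(\ind_SP\ind_S)\big)$. We use this for the eigenvalues of $T_p$ above $1/2$, of which there are at most $2N$. The others contribute at most $2N$ to $\Lc(T_p)$. Finally $2+2\log4<5$.
\end{proof}

\subsection*{One-dimensional estimate}

Our only non-elementary input for the upper bounds is the following theorem.

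\begin{theo}[Nazarov \cite{Naz}]\label{theo:1d}
There is $C_0\ge1$ such that, for all $A,B\subset\R$ of finite measure and all $h\in L^2(\R)$,
$$
\|h\|^2\le C_0e^{C_0|A||B|}\big(\|h\|_{A^c}^2+\|\widehat h\|_{B^c}^2\big).
$$
\end{theo}

We need a version whose constant tends to $1$ for small sets. For $A,B\subset\R^n$, let $\gamma(A,B)$ be the least $\gamma\in[0,\infty]$ such that every $h\in L^2(\R^n)$ satisfies both
\begin{equation}\label{eq:gamma}
\|h\|^2\le e^{\gamma}\big(\|h\|_{A^c}^2+2\|\widehat h\|_{B^c}^2\big)
\quad\text{and}\quad
\|h\|^2\le e^{\gamma}\big(2\|h\|_{A^c}^2+\|\widehat h\|_{B^c}^2\big).
\end{equation}

\begin{lemme}\label{lem:small}
In every dimension, $\gamma(A,B)\le4|A||B|$ if $|A||B|\le1/4$. Consequently there is $\kappa$ such that $\gamma(A,B)\le\kappa|A||B|$ for all $A,B\subset\R$ of finite measure.
\end{lemme}

\begin{proof}
Let $\varepsilon=|A||B|\le 1/4$. As in \cite{DS}, the Hilbert--Schmidt norm of $\ind_AP_B$ is $\sqrt\varepsilon$, so $\|h\|_A\le\sqrt\varepsilon\|h\|+\|\widehat h\|_{B^c}$. Therefore
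$$
(1-2\varepsilon)\|h\|^2\le\|h\|_{A^c}^2+2\|\widehat h\|_{B^c}^2,
$$
and $1-2\varepsilon\ge e^{-4\varepsilon}$. The second inequality of \eqref{eq:gamma} is symmetric. For $\varepsilon\ge1/4$ and $n=1$, Theorem~\ref{theo:1d} gives $\gamma\le(4\log C_0+C_0)\varepsilon$.
\end{proof}

\subsection{Translation-invariant kernels}\label{sec:inv}

\begin{theo}[Vacancy bound]\label{theo:main}
For every $d\ge1$ there is $C_d$ such that, under Hypothesis~\ref{hyp:inv}, every integrable $p:\R^d\to[0,1]$ satisfies
$$
\exp\big(-N-C_dN^{1+1/d}\big)\le\Det(I-T_p)\le\exp(-N).
$$
In particular, these bounds hold for the vacancy probabilities and the Laplace transforms of Proposition~\ref{prop:laplace}.
\end{theo}

The main step is the case of two sets.

\begin{prop}\label{prop:sets}
Let $S,\Sigma\subset\R^d$ have finite measure and put $N=|S||\Sigma|$. Then
$$
\Lc(\ind_SP_\Sigma\ind_S)\le4^{d-1}N\big(d+2+2d\kappa N^{1/d}\big).
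$$
\end{prop}

Thus, for $N\ge1$ and $u\ge1$, at most $C_dN/u$ eigenvalues of $\ind_SP_\Sigma\ind_S$ satisfy $1-t_n<\exp(-uN^{1/d})$. This is the averaged form of the conjecture on \eqref{eq:UP}.

\begin{proof}
We may assume $N>0$. If $|S_n\triangle S|\to0$, then $\ind_{S_n}P_\Sigma\to\ind_SP_\Sigma$ in Hilbert--Schmidt norm and the determinants converge. So we may also assume that $S$ is a finite union of bounded half-open boxes. Let $W$ be the range of $P_\Sigma$. As in Appendix~\ref{sec:appendix}, $W[A]$ denotes the closure of $L^2(A)+W$.

Write $x^i=(x_1,\dots,x_i)$ and
$$
s_0=|S|,\qquad s_i(x^i)=\big|\{y\in\R^{d-i}:(x^i,y)\in S\}\big|\quad(1\le i\le d-1).
$$
The \emph{type} of $x\in S$ is the vector $\jj=(j_1,\dots,j_{d-1})\in\Z^{d-1}$ defined by $2^{j_i}<s_i(x^i)\le2^{j_i+1}$. Only finitely many types occur, and for $d=1$ there is just one. Let $B_\jj$ be the set of points of type $\jj$, and let $A_\jj$ be the set of points of $S$ whose type is lexicographically larger than $\jj$. Put
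$$
T_\jj=\ind_{B_\jj}\Pi_\jj\ind_{B_\jj},
$$
where $\Pi_\jj$ is the orthogonal projection onto $W[A_\jj]$. We prove two lemmas below.

\begin{lemme}\label{lem:norm}
With $\tau=2N^{1/d}$, every type satisfies $\|T_\jj\|\le1-\big(1+(2e^{\kappa\tau})^d\big)^{-1}$.
\end{lemme}

\begin{lemme}\label{lem:trace}
We have $\sum_\jj\Tr T_\jj\le4^{d-1}N$.
\end{lemme}

Add the pieces $B_\jj$ one at a time, in decreasing lexicographic order, and apply Proposition~\ref{prop:chain} at each step. By the lemmas the determinant stays positive, so that proposition does apply, and
$$
\Lc(\ind_SP_\Sigma\ind_S)=\sum_\jj\Lc(T_\jj).
$$
We conclude by \eqref{eq:basic} and the two lemmas, since $1+\log\big(1+(2e^{\kappa\tau})^d\big)\le d+2+d\kappa\tau$.
\end{proof}

Both lemmas use the following sets, attached to a type $\jj$. Let $D_0=\R^0$ be a single point, of measure $1$. For $1\le i\le d-1$ define subsets of $\R^i$ by
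$$
X_i=\{x^i:\ x^{i-1}\in D_{i-1},\ s_i(x^i)>2^{j_i}\},\qquad
D_i=\{x^i\in X_i:\ s_i(x^i)\le2^{j_i+1}\}.
$$
They depend only on $(j_1,\dots,j_i)$. Finally put $X_d=D_d=B_\jj=S\cap(D_{d-1}\times\R)$. By the definition of the lexicographic order,
\begin{equation}\label{eq:A}
A_\jj=S\cap\bigcup_{i=1}^{d-1}\big((X_i\setminus D_i)\times\R^{d-i}\big).
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:norm}]
Define the real number $j_0$ by $2^{j_0+1}=|S|$, and set $j_d=0$ and $u_i=2^{j_{i-1}+1-j_i}$ for $1\le i\le d$. Then $u_1\cdots u_d=2^{d-1}|S|$. For $x^{i-1}\in D_{i-1}$, the section of $X_i$ above $x^{i-1}$ has length at most $u_i$. For $i<d$ this is Markov's inequality, because $\int s_i\,dx_i=s_{i-1}\le2^{j_{i-1}+1}$. For $i=d$ the length is $s_{d-1}\le u_d$.

On the frequency side, let $Y_0=\Sigma$ and
$$
Y_i=\big\{\eta\in\R^{d-i}:\ |\{t\in\R:(t,\eta)\in Y_{i-1}\}|>\tau/u_i\big\},\qquad1\le i\le d .
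$$
Markov's inequality gives $|Y_i|\le u_i|Y_{i-1}|/\tau$. Hence $u_d|Y_{d-1}|\le2^{d-1}N/\tau^{d-1}\le\tau$, which means that $Y_d$ is empty.

Let $w\in W$, and let $g_i$ be the Fourier transform of $w$ in its last $d-i$ variables. Put
$$
e_i=\int_{D_i\times Y_i^c}|g_i|^2 .
$$
Then $e_0=\|\widehat w\|_{\Sigma^c}^2=0$ and $e_d=\|w\|_{B_\jj}^2$.

Fix $1\le i\le d$. For almost every $x^{i-1}\in D_{i-1}$ and $\eta\notin Y_i$, the function $h=g_i(x^{i-1},\cdot,\eta)$ of one variable has Fourier transform $g_{i-1}(x^{i-1},\cdot,\eta)$. Apply the first inequality of \eqref{eq:gamma} to $h$, with the section of $X_i$ above $x^{i-1}$ and the section of $Y_{i-1}$ above $\eta$. The product of their lengths is at most $\tau$, so Lemma~\ref{lem:small} allows the exponent $\kappa\tau$. Integrating in $(x^{i-1},\eta)$ and using Plancherel's theorem in the last $d-i$ variables, we get
$$
e_i\le e^{\kappa\tau}\big(\|w\|_{O_i}^2+2e_{i-1}\big),\qquad O_i=\{x:\ x^{i-1}\in D_{i-1},\ x^i\notin X_i\}.
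$$
The sets $O_i$ are pairwise disjoint. By \eqref{eq:A} they do not meet $H=A_\jj\cup B_\jj$. Therefore
$$
\|w\|_{B_\jj}^2\le\Theta\,\|w\|_{H^c}^2,\qquad\Theta=(2e^{\kappa\tau})^d .
$$

Now let $v\in L^2(B_\jj)$, $f\in L^2(A_\jj)$ and $w\in W$. By the last inequality and the Cauchy--Schwarz inequality,
$$
\|v\|^2\le\big(\|v-w\|_{B_\jj}+\sqrt\Theta\,\|w\|_{H^c}\big)^2\le(1+\Theta)\,\|v-f-w\|^2 .
$$
So $\|v\|^2-\langle v,T_\jj v\rangle=\dist(v,W[A_\jj])^2\ge\|v\|^2/(1+\Theta)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:trace}]
For $0\le i\le d-1$ let
$$
Z_i=\bigcup_{l=1}^{i}\big((X_l\setminus D_l)\times\R^{d-l}\big),\qquad Z_0=\emptyset .
$$
The space $W[Z_i]$ is invariant under translations of the last $d-i$ variables. Its density, in the sense of Appendix~\ref{sec:appendix}, is therefore a function $r_i(x^i)$, and $r_0=|\Sigma|$. Define
$$
m_i=m_i(j_1,\dots,j_i)=\int_{D_i}r_is_i\,dx^i,\qquad\text{so that } m_0=N .
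$$
By \eqref{eq:A} we have $A_\jj\subset Z_{d-1}$. Densities increase with the space, so
$$
\Tr T_\jj\le\int_{B_\jj}r_{d-1}(x^{d-1})\,dx=m_{d-1}.
$$
For $1\le i\le d-1$, apply Proposition~\ref{prop:cylinder} to $U=W[Z_{i-1}]$ and to the disjoint sets $X_i\setminus D_i$ and $D_i$. This gives
$$
m_i\le2^{j_i+1}\int_{D_i}r_i\,dx^i\le2^{j_i+1}\int_{X_i}r_{i-1}(x^{i-1})\,dx^i .
$$
Sum over $j_i\in\Z$, with $j_1,\dots,j_{i-1}$ fixed. Since $\sum_{j:\,2^j<s}2^{j+1}\le4s$,
$$
\sum_{j_i}m_i\le4\int_{D_{i-1}\times\R}r_{i-1}(x^{i-1})s_i(x^i)\,dx^i=4m_{i-1}.
$$
Summing successively over $j_{d-1},\dots,j_1$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:main}]
The upper bound is $\Lc(T_p)\ge\Tr T_p$. For $N\le1/2$ the lower bound follows from Proposition~\ref{prop:reduction}, as $N^2\le N^{1+1/d}$. For $N>1/2$, take $\Sigma=\{\varphi>1/2\}$ and $S=\{p>1/2\}$. Then $\K\le(I+P_\Sigma)/2$ and $|S||\Sigma|\le4N$. Propositions~\ref{prop:reduction} and~\ref{prop:sets} give $\Lc(T_p)\le C_dN^{1+1/d}$.
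\end{proof}

\subsection{Nazarov's inequality in higher dimension}\label{sec:naz}

We now turn from the product of the numbers $1-t_n$ to the smallest of them.

\begin{theo}[Uncertainty principle]\label{theo:nazarov}
Let $d\ge2$, and let $S,\Sigma\subset\R^d$ have finite measure. Inequality \eqref{eq:UP} holds, with a constant $C$ depending only on $d$, for the following values of $\omega$.
\begin{enumerate}[(i)]
\item $\omega=(|S||\Sigma|)^{1/2}$. This value is optimal for $d=2$.
\item $\omega=\big(1+(|S||\Sigma|)^{1/d}\big)\,\log^{d-2}(e+\diam S\cdot\diam\Sigma)$, if both sets are bounded.
\end{enumerate}
\end{theo}

Write $\R^d=\R\times\R^{d-1}$, with space variables $(x,y)$ and frequency variables $(\xi,\eta)$. Consider the sections
$$
S_x=\{y:(x,y)\in S\},\qquad\Sigma^\eta=\{\xi:(\xi,\eta)\in\Sigma\}.
$$
For a parameter $\theta>0$ and $j\in\Z$, put
$$
X_j=\{x:|S_x|>2^j\},\qquad Y_j=\{\eta:|\Sigma^\eta|>\theta2^j\}.
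$$
These sets decrease with $j$, and Fubini's theorem gives
\begin{equation}\label{eq:layers}
\sum_j2^j|X_j|\le2|S|,\qquad\sum_j2^j|Y_j|\le2|\Sigma|/\theta .
\end{equation}

\begin{prop}\label{prop:stairs}
With the convention $\sup\emptyset=0$, let
$$
\alpha_j=\sup_{x\in X_j\setminus X_{j+1}}\gamma(S_x,Y_j),\qquad
\beta_j=\sup_{\eta\in Y_j\setminus Y_{j+1}}\gamma(X_{j+1},\Sigma^\eta).
$$
Then $\gamma(S,\Sigma)\le\log2+\sum_{j\in\Z}(\alpha_j+\beta_j)$.
\end{prop}

\begin{proof}
We may assume that the sum is finite. Let $f\in L^2(\R^d)$, and let $g(x,\eta)$ be its Fourier transform in $y$. Put
$$
a(x)=\|f(x,\cdot)\|_{(S_x)^c}^2,\qquad b(\eta)=\|\widehat f(\cdot,\eta)\|_{(\Sigma^\eta)^c}^2 ,
$$
so that $\int a=\|f\|_{S^c}^2$ and $\int b=\|\widehat f\|_{\Sigma^c}^2$. Let $E_j$ be the integral of $|g|^2$ outside $X_j\times Y_j$, and $E_j'$ its integral outside $X_{j+1}\times Y_j$.

For almost every $x\in X_j\setminus X_{j+1}$, the second inequality of \eqref{eq:gamma}, applied to $f(x,\cdot)$, reads
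$$
\|g(x,\cdot)\|^2\le e^{\alpha_j}\big(\|g(x,\cdot)\|_{Y_j^c}^2+2a(x)\big).
$$
The other values of $x$ contribute equally to $E_j$ and $E_j'$. Hence
$$
E_j'\le e^{\alpha_j}\Big(E_j+2\int_{X_j\setminus X_{j+1}}a\Big).
$$
In the same way, the first inequality of \eqref{eq:gamma}, applied to $g(\cdot,\eta)$ for $\eta\in Y_j\setminus Y_{j+1}$, gives
$$
E_{j+1}\le e^{\beta_j}\Big(E_j'+2\int_{Y_j\setminus Y_{j+1}}b\Big).
$$

As $j\to+\infty$, $E_j$ tends to $\|f\|^2$. As $j\to-\infty$, it tends to the integral of $|g|^2$ over the set where $|S_x|=0$ or $|\Sigma^\eta|=0$. This limit is at most $\int_{\{|S_x|=0\}}a+\int_{\{|\Sigma^\eta|=0\}}b$. All the domains of integration of $a$ that have appeared are disjoint, and so are those of $b$. Iterating the two inequalities thus yields
$$
\|f\|^2\le2\exp\Big(\sum_j(\alpha_j+\beta_j)\Big)\Big(\int a+\int b\Big).\qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:nazarov}]
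Let $N=|S||\Sigma|$, which we may assume positive. By Lemma~\ref{lem:small} and \eqref{eq:layers},
\begin{equation}\label{eq:beta}
\sum_j\beta_j\le\kappa\theta\sum_j2^{j+1}|X_{j+1}|\le2\kappa\theta|S| .
\end{equation}

(i) Suppose that $\gamma(A,B)\le\kappa_{d-1}|A||B|$ in $\R^{d-1}$. This is true for $d=2$ by Lemma~\ref{lem:small}. Then
$$
\sum_j\alpha_j\le\kappa_{d-1}\sum_j2^{j+1}|Y_j|\le4\kappa_{d-1}|\Sigma|/\theta .
$$
With $\theta=(|\Sigma|/|S|)^{1/2}$, Proposition~\ref{prop:stairs} gives
$$
\gamma(S,\Sigma)\le\log2+(2\kappa+4\kappa_{d-1})\sqrt N ,
$$
which is the claim. Together with Lemma~\ref{lem:small} for $N\le1/4$, it also gives $\gamma(S,\Sigma)\le\kappa_dN$, so the induction continues. For optimality in the plane, take $f(x)=e^{-\pi|x|^2}$ and $S=\Sigma=B(0,r)$. Then $\|f\|_{S^c}^2=\|\widehat f\|_{\Sigma^c}^2=e^{-2\sqrt N}\|f\|^2$.

(ii) Put $\Delta=\diam S\cdot\diam\Sigma$ and $\Lambda=\log(e+\Delta)$. We show by induction on $d$ that
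$$
\gamma(S,\Sigma)\le C_d\big(1+N^{1/d}\big)\Lambda^{d-2}.
$$
The case $d=2$ is (i). Let $d\ge3$. Dilating $S$ and $\Sigma$ by inverse factors, we may assume $\diam\Sigma=1$. Then $|Y_j|\le1$, $\diam Y_j\le1$ and $\diam S_x\le\Delta$. Choose $\theta=N^{1/d}/|S|$, so that \eqref{eq:beta} is at most $2\kappa N^{1/d}$.

For $j\le0$ we have $\alpha_j\le\kappa_{d-1}2^{j+1}$, and these terms have a bounded sum. For $2^j\ge\Delta^{d-1}$ the set $X_j$ is empty. At most $2d\Lambda$ indices remain. For each of them and for $x\in X_j\setminus X_{j+1}$,
$$
|S_x||Y_j|\le2|\Sigma|/\theta=2N^{(d-1)/d}.
$$
The induction hypothesis gives $\alpha_j\le2C_{d-1}(1+N^{1/d})\Lambda^{d-3}$, and Proposition~\ref{prop:stairs} concludes.
\end{proof}

\subsection{Kernels of Ginibre type}\label{sec:gin}

\begin{theo}[Vacancy bound for kernels of Ginibre type]\label{theo:ginibre}
There is an absolute constant $C$ such that, under Hypothesis~\ref{hyp:gin}, every integrable $p:\R^2\to[0,1]$ satisfies
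$$
\exp\big(-N-CN^2\big)\le\Det(I-T_p)\le\exp(-N).
$$
\end{theo}

To a Hilbert--Schmidt operator on $L^2(\R)$ with kernel $H(x,y)$, associate the function
$$
u_H(q,\xi)=\int_\R H\big(x+\tfrac q2,x-\tfrac q2\big)e^{-2\pi i\xi x}\,dx .
$$
The map $H\mapsto u_H$ is unitary onto $L^2(\R^2)$. It turns products of operators into twisted convolutions \cite[Ch.~1]{Fol}:
\begin{equation}\label{eq:twisted}
u_{GH}(z)=\int_{\R^2}u_G(z-w)\,e^{-i\pi z\wedge w}\,u_H(w)\,dw .
\end{equation}
When $H(x,y)=f(x)\overline{g(y)}$, the function $u_H$ is, up to a phase, the short-time Fourier transform of $f$ with window $g$.

\begin{prop}\label{prop:rank}
There is an absolute constant $C$ such that, for every $H$ of rank at most $r$ and every $S\subset\R^2$ of finite measure,
$$
\|u_H\|^2\le Ce^{Cr|S|}\,\|u_H\|_{S^c}^2 .
$$
\end{prop}

For $r=1$ the rate is optimal: Gaussian $f$ and $g$ give $|u_H(z)|^2=e^{-\pi|z|^2}$, whose integral outside a centered disc $S$ is $e^{-|S|}$.

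\begin{proof}
Assume $r\ge1$, and fix a representation $H(x,y)=\sum_{l\le r}f_l(x)g_l(y)$, valid everywhere, with Borel functions $f_l,g_l$. Put
$$
h_q(x)=H\big(x+\tfrac q2,x-\tfrac q2\big),\qquad m(q)=\|h_q\|^2,\qquad a(q)=\|\widehat{h_q}\|_{(S_q)^c}^2,
$$
where $S_q=\{\xi:(q,\xi)\in S\}$. Then $\int m=\|u_H\|^2$ and $\int a=\|u_H\|_{S^c}^2$.

\smallskip
\emph{Step 1: use of the rank.} Let $m(q)<\infty$ and $\delta>0$, and suppose that $\sum_{n\ne0}m(q+n\delta)<\infty$. For $x\in[0,\delta)$, the matrix
$$
Q_{ik}=H\big(x+i\delta+\tfrac q2,\,x+k\delta-\tfrac q2\big)=h_{q+(i-k)\delta}\big(x+\tfrac{i+k}2\delta\big),\qquad i,k\in\Z,
$$
has rank at most $r$. It is Hilbert--Schmidt for almost every $x$. Let $I_x$ index $r$ diagonal entries of largest modulus, ties being broken by a fixed enumeration of $\Z$. The Eckart--Young theorem, applied to the approximation of the diagonal part of $Q$ by $Q$, gives
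$$
\sum_{i\notin I_x}|h_q(x+i\delta)|^2\le\sum_{i\ne k}|Q_{ik}|^2 .
$$
Integrate over $x\in[0,\delta)$. The set $B=\{x+i\delta:\ x\in[0,\delta),\ i\in I_x\}$ has measure $r\delta$, and we obtain $\|h_q\|_{B^c}^2\le\sum_{n\ne0}m(q+n\delta)$. Lemma~\ref{lem:small}, applied to $B$ and $S_q$, yields
\begin{equation}\label{eq:diag}
m(q)\le e^{\kappa r\delta|S_q|}\Big(\sum_{n\ne0}m(q+n\delta)+2a(q)\Big).
\end{equation}

\emph{Step 2: choice of the lattice.} For $L>0$ and measurable $\psi\ge0$,
\begin{equation}\label{eq:avg}
\frac1L\int_L^{2L}\sum_{n\ne0}\psi(q+n\delta)\,d\delta
=\frac1L\int_\R\psi(q+t)\sum_{\frac{|t|}{2L}\le n\le\frac{|t|}L}\frac1n\,dt\le\frac2L\int\psi .
\end{equation}
For $j\in\Z$ let
$$
X_j=\{q:|S_q|>2^j\},\qquad E_j=\int_{X_j^c}m,\qquad\varepsilon_j=r2^j|X_j|,\qquad L=4|X_j|+\frac1{r2^j}.
$$
Fix $q\in X_j\setminus X_{j+1}$ with $m(q)<\infty$, and choose $\delta$ uniformly in $[L,2L]$. By \eqref{eq:avg} with $\psi=\ind_{X_j}$, the probability that $q+n\delta\in X_j$ for some $n\ne0$ is at most $1/2$. By \eqref{eq:avg} with $\psi=m\ind_{X_j^c}$, the probability that $\sum_{n\ne0}\psi(q+n\delta)>6E_j/L$ is at most $1/3$. Some $\delta$ avoids both events. For this $\delta$ we have $r\delta|S_q|\le4(1+4\varepsilon_j)$, so \eqref{eq:diag} gives
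$$
m(q)\le e^{4\kappa(1+4\varepsilon_j)}\big(6E_j/L+2a(q)\big).
$$

\emph{Step 3: iteration.} Integrate over $q\in X_j\setminus X_{j+1}$ and use $|X_j|/L\le\varepsilon_j$. With $C_1=16\kappa+6e^{4\kappa}$, we find
$$
E_{j+1}\le e^{C_1\varepsilon_j}\Big(E_j+2e^{4\kappa}\int_{X_j\setminus X_{j+1}}a\Big).
$$
Now $E_j\to\int m$ as $j\to+\infty$, and $E_j\to\int_{\{|S_q|=0\}}a$ as $j\to-\infty$. Since $\sum_j\varepsilon_j\le2r|S|$, we conclude that $\int m\le2e^{4\kappa}e^{2C_1r|S|}\int a$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:ginibre}]
As for Theorem~\ref{theo:main}, only the lower bound for $N>1/2$ needs proof. Dilations and complex conjugation of the kernel preserve $N$ and the determinant, so we may assume $b=1$. Let $G$ be the operator with $u_G=k$. By \eqref{eq:twisted} we have $\K u_H=u_{GH}$, and hence $0\le G\le I$. The inequality $\K^2\le\K$, read on the diagonal of these continuous kernels, gives $\Tr(G^2)=\|k\|^2\le\lambda$.

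The spectral projection $G'$ of $G$ on $(1/2,1]$ therefore has rank $r\le4\lambda$. Define the projection $P$ by $Pu_H=u_{G'H}$, so that $\K\le(I+P)/2$. By \eqref{eq:twisted}, the squared Hilbert--Schmidt norm of $\sqrt p\,P$ is $r\int p$. Likewise, for $S=\{p>1/2\}$,
$$
\Tr(\ind_SP\ind_S)=r|S|\le8N .
$$
Every function in the range of $P$ is of the form $u_H$ with $H$ of rank at most $r$. Proposition~\ref{prop:rank} thus gives $\|\ind_SP\ind_S\|\le1-C^{-1}e^{-8CN}$. By \eqref{eq:basic} and Proposition~\ref{prop:reduction},
$$
\Lc(T_p)\le8N(1+\log C+8CN)+5N\le C'N^2 .\qedhere
$$
\end{proof}

\section{Examples}\label{sec:examples}

The min-max principle shows that $\Lc(T_p)$ increases with $p$ and with $\K$. We use this in both examples.

\subsection{Ginibre process}

The Ginibre process of intensity $\lambda$ satisfies Hypothesis~\ref{hyp:gin} with $b=\lambda$ and $k(z)=\lambda e^{-\pi\lambda|z|^2/2}$. (The kernel given this name in \cite{BCG} has no phase factor and is translation invariant.) For a growing disc $A$, the probability that $A$ contains no center is $\exp\big(-(\frac14+o(1))(\lambda|A|)^2\big)$, see \cite[Ch.~7]{HKPV}. The mean number $N$ of balls meeting $A$ is equivalent to $\lambda|A|$. Hence the exponent $2$ in Theorem~\ref{theo:ginibre} cannot be lowered.

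\subsection{Bessel process}

For the Bessel process of intensity $\lambda$, $\varphi$ is the indicator function of a ball of volume $\lambda$. In the zoom-out of \cite{BCG}, the radii are multiplied by $\rho\to0$ and the intensity $\lambda(\rho)$ tends to infinity. Let $M_\rho$ be the resulting field. The next statement holds in each of the three regimes. It shows that the repulsion, although absent from the fluctuations, changes the order of the lower tail. It also shows that the exponent in Theorem~\ref{theo:main} is optimal.

\begin{cor}
Let $R>0$ almost surely, and let $\mu$ be a finite positive measure whose support is compact and has non-empty interior. As $\rho\to0$, the quantity $-\log\pp\big(M_\rho(\mu)=0\big)$ is of order $\lambda(\rho)^{1+1/d}$ for Bessel centers, and of order $\lambda(\rho)$ for Poisson centers.
\end{cor}

\begin{proof}
Here $p(x)=\pp\big(\mu(B(x,\rho R))>0\big)$. This function equals $1$ on the support of $\mu$, and $\int p$ is bounded for $\rho\le1$. So $N$ is of order $\lambda(\rho)$. This settles the Poisson case and, by Theorem~\ref{theo:main}, the upper bound in the Bessel case.

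For the lower bound, replace $p$ and $\varphi$ by the indicator functions of cubes on which they equal $1$. The product $c$ of their side lengths can be taken of order $\lambda(\rho)^{1/d}$. The operator becomes the $d$-th tensor power of a sine-kernel operator on an interval, with trace $c$ and eigenvalues $t_n$. Widom \cite{Widom} proved that
$$
-\sum_n\log(1-t_n)\sim\pi^2c^2/8\qquad(c\to\infty).
$$
Each term of the sum is at most $\kappa c$ by Lemma~\ref{lem:small}. The terms smaller than $c/2$ contribute at most $c^2+2c$, because at most $2c$ eigenvalues exceed $1/2$. Since $\pi^2/8>6/5$, at least $c/(5\kappa)$ eigenvalues exceed or equal $1-e^{-c/2}$ when $c$ is large. Any product of $d$ of them is at least $1-de^{-c/2}$. Therefore $\Lc(T_p)\ge(c/5\kappa)^d(c/2-\log d)$.
\end{proof}

\section{Comments}\label{sec:comments}

\subsection{The top eigenvalue in dimension at least three}

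For $d\ge3$ we do not know whether \eqref{eq:UP} holds with $\omega=(|S||\Sigma|)^{1/d}$ for all sets. In Proposition~\ref{prop:stairs}, the expected bound on $\alpha_j$ is then a concave power of $2^j|Y_j|$, and such bounds do not add up well over many comparable levels. Theorem~\ref{theo:nazarov}(ii) shows that a counterexample to the power $1/d$ would need $\diam S\cdot\diam\Sigma$ to grow faster than every power of $|S||\Sigma|$. Proposition~\ref{prop:sets} shows that it could involve only $o(|S||\Sigma|)$ eigenvalues.

\subsection{$\alpha$-determinantal processes}

For $\alpha=-1/m$, an $\alpha$-determinantal process with operator $\K$ is a superposition of $m$ independent determinantal processes with operator $\K/m$ \cite{ST}. If $\K/m$ satisfies Hypothesis~\ref{hyp:inv}, Theorem~\ref{theo:main} gives the lower bound $\exp\big(-N-C_d|\alpha|^{1/d}N^{1+1/d}\big)$. It tends to the Poissonian value as $\alpha\to0$.

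\appendix
\section{Appendix: Conditioning on vacancy}\label{sec:appendix}

Let $U$ be a closed subspace of $L^2(\R^d)$, with projection $P_U$ and orthonormal basis $(e_n)$. Its \emph{density} is $\varrho_U=\sum_n|e_n|^2\in[0,\infty]$. Since $\int_B\varrho_U=\Tr(\ind_BP_U\ind_B)$, the density does not depend on the basis, up to a null set. Using nested bases, one sees that $\varrho_U$ increases with $U$. One also sees that $\varrho_{U_n}\uparrow\varrho_U$ when the spaces $U_n$ increase and have dense union in $U$.

Let $U[A]$ be the closure of $L^2(A)+U$. Outside $A$, the projection onto $U[A]$ is the kernel of the determinantal process associated with $U$, conditioned to have no point in $A$; see \cite{Lyons} for the discrete case. The first two statements below are classical in that language. We prove all three directly.

\begin{prop}\label{prop:chain}
Let $A,B$ be disjoint, with $\int_{A\cup B}\varrho_U<\infty$ and $\Lc(\ind_AP_U\ind_A)<\infty$. Then
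$$
\Lc(\ind_{A\cup B}P_U\ind_{A\cup B})=\Lc(\ind_AP_U\ind_A)+\Lc(\ind_BP_{U[A]}\ind_B).
$$
\end{prop}

\begin{proof}
Write the compression of $I-P_U$ to $L^2(A)\oplus L^2(B)$ in blocks. The first diagonal block is invertible. So the determinant is the product of the determinants of this block and of its Schur complement. The quadratic form of the Schur complement at $v\in L^2(B)$ is
$$
\min_{f\in L^2(A)}\|(I-P_U)(f+v)\|^2=\dist(v,U[A])^2 .
$$
Hence the Schur complement is $I-\ind_BP_{U[A]}\ind_B$.
\end{proof}

\begin{prop}\label{prop:conserv}
If $A,B$ are disjoint, then $\int_B\varrho_{U[A]}\le\int_{A\cup B}\varrho_U$.
\end{prop}

\begin{proof}
Assume that the right-hand side is finite. Choose a basis $(e_n)$ of $U$ made of eigenvectors of $P_U\ind_AP_U$, with eigenvalues $t_n$, so that $\sum t_n=\int_A\varrho_U$. The functions $\ind_{A^c}e_n$ are orthogonal, have squared norms $1-t_n$, and span the orthogonal complement of $L^2(A)$ in $U[A]$. Therefore
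$$
\int_B\varrho_{U[A]}=\sum_{t_n<1}\frac{\|e_n\|_B^2}{1-t_n}
=\sum_{t_n<1}\Big(\|e_n\|_B^2+t_n\frac{\|e_n\|_B^2}{1-t_n}\Big)\le\int_B\varrho_U+\sum_nt_n .\qedhere
$$
\end{proof}

Now write $\R^d=\R^i\times\R^{d-i}$ with $1\le i<d$. If $U$ is invariant under translations of the second variable, then $\varrho_U$ is almost everywhere a function of the first variable alone.

\begin{prop}\label{prop:cylinder}
Let $U$ have this invariance, and let $X,D\subset\R^i$ be disjoint. Then
$$
\int_D\varrho_{U[X\times\R^{d-i}]}(x)\,dx\le\int_{X\cup D}\varrho_U(x)\,dx .
$$
\end{prop}

\begin{proof}
Let $Q_r=[-r,r]^{d-i}$, let $Q=[0,1]^{d-i}$, and let $\varrho_r$ be the density of $U[X\times Q_r]$. For $r\ge1$ and $t\in Q_L$, invariance and monotonicity give
$$
\int_{D\times Q}\varrho_r\le\int_{D\times(Q+t)}\varrho_{L+r}.
$$
Integrate over $t\in Q_L$ and apply Proposition~\ref{prop:conserv}:
$$
|Q_L|\int_{D\times Q}\varrho_r\le\int_{D\times Q_{L+r}}\varrho_{L+r}\le|Q_{L+r}|\int_{X\cup D}\varrho_U(x)\,dx .
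$$
Divide by $|Q_L|$ and let $L\to\infty$. Then let $r\to\infty$, using monotone convergence.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{AB} W.~O. Amrein, A.~M. Berthier. On support properties of $L^p$-functions and their Fourier transforms. \emph{J. Funct. Anal.} 24, 1977.

\bibitem{Ben} M. Benedicks. On Fourier transforms of functions supported on sets of finite Lebesgue measure. \emph{J. Math. Anal. Appl.} 106, 1985.

\bibitem{BEK} H. Bierm\'e, A. Estrade, I. Kaj. Self-similar random fields and rescaled random balls models. \emph{J. Theoret. Probab.} 23, 2010.

\bibitem{BL} C.~A.~N. Biscio, F. Lavancier. Quantifying repulsiveness of determinantal point processes. \emph{Bernoulli} 22, 2016.

\bibitem{BY} B. B{\l}aszczyszyn, D. Yogeshwaran. On comparison of clustering properties of point processes. \emph{Adv. in Appl. Probab.} 46, 2014.

\bibitem{BCG} J.-C. Breton, A. Clarenne, R. Gobard. Macroscopic analysis of determinantal random balls. arXiv:1504.04513.

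\bibitem{DS} D.~L. Donoho, P.~B. Stark. Uncertainty principles and signal recovery. \emph{SIAM J. Appl. Math.} 49, 1989.

\bibitem{FG} C. Fern\'andez, A. Galbis. Annihilating sets for the short time Fourier transform. \emph{Adv. Math.} 224, 2010.

\bibitem{Fol} G.~B. Folland. \emph{Harmonic Analysis in Phase Space}. Princeton University Press, 1989.

\bibitem{GKP} S. Ghosh, M. Krishnapur, Y. Peres. Continuum percolation for Gaussian zeroes and Ginibre eigenvalues. arXiv:1211.2514.

\bibitem{GLS} G. Gouraud, P. Le Doussal, G. Schehr. Hole probability for noninteracting fermions in a $d$-dimensional trap. \emph{Europhys. Lett.} 137, 2022.

\bibitem{HKPV} J.~B. Hough, M. Krishnapur, Y. Peres, B. Vir\'ag. \emph{Zeros of Gaussian Analytic Functions and Determinantal Point Processes}. AMS, 2009.

\bibitem{Jam98} Ph. Jaming. Principe d'incertitude qualitatif et reconstruction de phase pour la transform\'ee de Wigner. \emph{C. R. Acad. Sci. Paris} 327, 1998.

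\bibitem{Jam07} Ph. Jaming. Nazarov's uncertainty principles in higher dimension. \emph{J. Approx. Theory} 149, 2007.

\bibitem{Jan} A.~J.~E.~M. Janssen. Proof of a conjecture on the supports of Wigner distributions. \emph{J. Fourier Anal. Appl.} 4, 1998.

\bibitem{KLNS} I. Kaj, L. Leskel\"a, I. Norros, V. Schmidt. Scaling limits for random fields with long-range dependence. \emph{Ann. Probab.} 35, 2007.

\bibitem{Kno} H. Knothe. Contributions to the theory of convex bodies. \emph{Michigan Math. J.} 4, 1957.

\bibitem{LMR} F. Lavancier, J. M{\o}ller, E. Rubak. Determinantal point process models and statistical inference. \emph{J. R. Stat. Soc. Ser. B} 77, 2015.

\bibitem{Lyons} R. Lyons. Determinantal probability measures. \emph{Publ. Math. IH\'ES} 98, 2003.

\bibitem{Mes} R. Meshulam. An uncertainty inequality for finite abelian groups. \emph{European J. Combin.} 27, 2006.

\bibitem{NR} E.~K. Narayanan, P.~K. Ratnakumar. Benedicks' theorem for the Heisenberg group. \emph{Proc. Amer. Math. Soc.} 138, 2010.

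\bibitem{Naz} F.~L. Nazarov. Local estimates for exponential polynomials and their applications to inequalities of the uncertainty principle type. \emph{St. Petersburg Math. J.} 5, 1994.

\bibitem{NT} F. Nicola, P. Tilli. The Faber--Krahn inequality for the short-time Fourier transform. \emph{Invent. Math.} 230, 2022.

\bibitem{ST} T. Shirai, Y. Takahashi. Random point fields associated with certain Fredholm determinants I. \emph{J. Funct. Anal.} 205, 2003.

\bibitem{Sos} A. Soshnikov. Determinantal random point fields. \emph{Russian Math. Surveys} 55, 2000.

\bibitem{TSZ} S. Torquato, A. Scardicchio, C.~E. Zachary. Point processes in arbitrary dimension from fermionic gases, random matrix theory, and number theory. \emph{J. Stat. Mech.}, P11019, 2008.

\bibitem{Widom} H. Widom. The asymptotics of a continuous analogue of orthogonal polynomials. \emph{J. Approx. Theory} 77, 1994.

\bibitem{Wil} E. Wilczok. New uncertainty principles for the continuous Gabor transform and the continuous wavelet transform. \emph{Doc. Math.} 5, 2000.

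\bibitem{Zhou} Y. Zhou. The higher-dimensional Shepp problem: an exact criterion for random ball coverings of tori. arXiv:2609.02156.

\end{thebibliography}

\end{document}
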